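\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\s}{\mathfrak s}
\newcommand{\p}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\sln}{\mathfrak{sl}}
\newcommand{\spn}{\mathfrak{sp}}
\newcommand{\son}{\mathfrak{so}}
\newcommand{\cO}{\mathcal O}
\newcommand{\vt}{\vartheta}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\crho}{\check\rho}
\newcommand{\pr}[1]{\langle #1\rangle}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\hgt}{ht}

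\begin{document}

\title[Birkhoff standard form]{Birkhoff standard form, self-dual systems,\\ and simple Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Birkhoff's problem asks whether a linear differential system of Poincar\'e rank $r$ at infinity
is meromorphically equivalent to a polynomial system of degree at most $r$. We solve this problem for
systems with coefficients in a simple Lie algebra $\g$. The answer is positive for all $r$ if and only if
$\g=\sln_2$ or $\g=\sln_3$. For every other $\g$ and all large $r$, the degree may have to exceed $r$
by a fixed fraction of $r$.

For self-dual systems the loss is large. If $\g$ is $\spn_{2n}$, $\son_{2n}$, or $\son_{2n+1}$ with
$n\geqslant 100$, then for all large $r$ there are systems which require degree at least $(5/3-2/\sqrt n)\,r$.
\end{abstract}

\maketitle

\section{Introduction}

A system of linear differential equations with a pole at $z=\infty$ can be written as
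\begin{equation}\label{system}
z\,\frac{dY}{dz}+A(z)Y=0,\qquad A(z)=A_rz^r+A_{r-1}z^{r-1}+\cdots,
\end{equation}
where the series converges for large $|z|$. If $A_r\ne0$, the number $r$ is the {\it Poincar\'e rank}.
The system is in {\it Birkhoff standard form} if $A(z)$ is a polynomial. The problem of bringing
\eqref{system} to this form goes back to \cite{Bi}. Gauge transformations which are holomorphic and invertible at infinity
do not suffice, see \cite{Ga,Ma}. {\it Birkhoff's problem} is whether a meromorphic gauge
transformation always produces a polynomial of degree at most $r$.

The answer is known to be positive if $A_r$ has distinct eigenvalues \cite{T}, for systems of two
equations \cite{JLP}, for systems of three equations \cite{Ba}, and for irreducible systems \cite{Bo2}.
Classes of reducible systems, including those of four or five equations with two irreducible blocks, are
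treated in \cite{BB,Bo3}. We do not know of a published solution for arbitrary systems of four or more equations.

In this paper we study the problem for systems with a structure group. We let $A(z)$ take values in a
simple Lie algebra $\g$, and we let the gauge transformations take values in the adjoint group of $\g$.
For example, if $\g=\spn_{N}$ or $\g=\son_N$, then the system is {\it self-dual}: its solutions carry a
nondegenerate bilinear form, and one asks for a standard form which displays this duality.
The classical problem is the case $\g=\sln_n$.

Let $b_\g(r)$ be the least number such that every $\g$-system of Poincar\'e rank at most $r$ has a standard
form of degree at most $b_\g(r)$. Let $h$ be the Coxeter number of $\g$. We show that if $\g\ne\sln_2,\sln_3$, then
\[
b_\g(r)>\Big(1+\frac1{4h^2}\Big)r
\]
for all large $r$, see Theorem \ref{thm all}. Thus $\sln_2$ and $\sln_3$ are the only simple Lie algebras
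for which Birkhoff's problem has a positive answer, see Corollary \ref{cor list}. They are
singled out by the following property: no simple root is orthogonal to the highest root.

\medskip

Our second result is a much stronger bound for self-dual systems. If $\g$ is symplectic or orthogonal of rank
$n\geqslant100$, then
\[
b_\g(r)\geqslant\Big(\frac53-\frac2{\sqrt n}\Big)r
\]
for all large $r$, see Theorem \ref{thm sd}. We do not determine the exact rate of growth of $b_\g(r)$.

\medskip

Here is an outline of the construction. Our systems are defined on $\C^*$ and take values in the
parabolic subalgebra attached to the highest root $\beta$. A standard form is the same as a choice of lattices at
$0$ and $\infty$ for which the connection has poles of the prescribed orders and the resulting bundle on $\mathbb P^1$ is trivial.
The residue at $0$ is a regular nilpotent element, so the lattices at $0$ are labeled by dominant
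coweights $\la$. At $\infty$ the Levi part of the system is totally ramified, which nearly fixes the Levi part of the
lattice. A logarithmic term at $\infty$ in the direction of $\beta$ then bounds $\pr{\beta,\la}$, and with it the whole
coweight $\la$. We choose the Levi part so that the bundle is unstable for every $\la$ within this bound.

Two ideas come from Bolibruch's counterexample to Hilbert's 21st problem \cite{Bo1}: a Jordan block forces an
order on the exponents, and an irreducible block may live on a nontrivial bundle. The description of lattices at $0$
is a form of Levelt's theory \cite{L}. The Levi parts of our systems are built on the pattern of opers \cite{DS} and of the
Frenkel--Gross connection \cite{FG}, using Kostant's cyclic elements \cite{K1}.

\medskip

The paper is arranged in the following way. In Section \ref{sec lie} we fix notation for Lie algebras and choose the
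leading terms of our systems. In Section \ref{sec form} we formulate the results. In Section \ref{sec adm} we
introduce admissible connections and study their lattices at $0$ and $\infty$. The theorems of
Section \ref{sec form} are proved in Section \ref{sec proof}.

\section{Lie algebras}\label{sec lie}

\subsection{Notation}
Let $\g$ be a simple Lie algebra over $\C$ and $G$ its adjoint group. Fix a Cartan subalgebra, simple roots
$\alpha_i$, $i\in I$, and Chevalley generators $e_i,f_i$. For a positive root $\gamma$, let $e_\gamma$ and
$f_\gamma$ be nonzero vectors of weights $\gamma$ and $-\gamma$, and let $\hgt\gamma$ be the height of $\gamma$.
Let $\beta$ be the highest root. Then $\hgt\beta=h-1$.

Set
\[
t=1/z,\qquad \cO=\C[[t]],\qquad K=\C((t)),\qquad \vt=z\,\frac{d}{dz}.
\]
We write $\ord_0$ for the $z$-adic order and $\ord_\infty$ for the $t$-adic order. The order of a vector is the
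minimum of the orders of its coordinates. For an integral coweight $\eta$, the element $z^\eta$ acts on vectors
of weight $\nu$ by $z^{\pr{\nu,\eta}}$.

\subsection{The grading by the highest root}
Everywhere except in Section \ref{sec form} we assume that $\g\ne\sln_2,\sln_3$. Equivalently, $h\geqslant4$.

The coroot $\check\beta$ defines a grading
\[
\g=\g_{-2}\oplus\g_{-1}\oplus\g_0\oplus\g_1\oplus\g_2,\qquad \g_2=\C e_\beta .
\]
The Levi subalgebra $\g_0$ has simple roots $\alpha_j$, $j\in J$, where
$J=\{j\in I\mid \pr{\alpha_j,\check\beta}=0\}$. Let $L\subset G$ be the corresponding Levi subgroup. Set
\[
\s=[\g_0,\g_0],\qquad \p=\s\oplus\g_1\oplus\g_2,\qquad
e_J=\sum_{j\in J}e_j,\qquad f_J=\sum_{j\in J}f_j,\qquad e'=\sum_{i\notin J}e_i.
\]
The element $e_\beta$ is central in $\p$. Let $\crho$ be the half-sum of the positive coroots of $\s$.
By a {\it coweight of $\s$} we mean a real linear combination of coroots of $\s$.

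The set $I\setminus J$ has two elements if $\g=\sln_n$, and one element otherwise. Let $i\mapsto i'$ be the
transposition of $I\setminus J$ in the first case and the identity in the second. We have
$\g_1=\bigoplus_{i\notin J}U_i$, where $U_i$ is the irreducible $\g_0$-module with lowest weight $\alpha_i$.
The bracket $U_i\times U_{k}\to\g_2$ is a perfect pairing if $k=i'$, and is zero otherwise.

\begin{lem}\label{lem weights}
We have $\pr{\alpha_i,\crho}=-(h-3)/2$ for $i\notin J$. If $\mu$ is a coweight of $\s$ with
$0\leqslant\pr{\alpha_j,\mu}\leqslant p$ for all $j\in J$, then $|\pr{\gamma,\mu}|\leqslant p(h-3)/2$ for
every weight $\gamma$ of $\g_1$.
\end{lem}
\begin{proof}
The highest weight of $U_i$ is $\beta-\alpha_{i'}$. It exceeds the lowest weight by a sum of $h-3$ simple roots
of $\s$, and the values of these two weights on $\crho$ are opposite. This gives the first claim.
On coweights of $\s$, the highest weight is a nonnegative combination of the $\alpha_j$, $j\in J$, and the lowest weight is a
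nonpositive one. This gives the second claim.
\end{proof}

In particular, $\s\ne0$ and $\dim U_i>1$. No weight of $\g_1$ is orthogonal to all roots of $\s$. Indeed, for $\g=\sln_n$ the
$U_i$ are the vector representation of $\s$ and its dual, and for other $\g$ such a root would be equal to $\beta/2$.

\subsection{Good elements}
For a simple ideal $\fa\subset\s$, let $P_\fa$ be a basic invariant polynomial of $\fa$ of the highest degree.
We regard it as a function on $\s$. Its degree is the Coxeter number $h_\fa$. We call $X\in\s[t]$ {\it good} if
\begin{enumerate}
\item $X(0)$ is nilpotent and $\ord_\infty P_\fa(X)=1$ for all $\fa$,
\item $\ad X$ is invertible on $\g_1(K)$.
\end{enumerate}

\begin{lem}\label{lem good}
Let $q=\sum q_\gamma e_\gamma$, where $q_\gamma\in\C$ and $\gamma$ runs over the positive roots of $\s$. Then $X=f_J+tq$
satisfies $(1)$ if $q_\delta\ne0$ for the highest root $\delta$ of every $\fa$. For generic $q$, the element $X$ is good.
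If $\g=\sln_n$, then $f_J+te_\delta$ is good.
\end{lem}
\begin{proof}
An invariant polynomial of degree $p$, evaluated at $f_J+q$, is weighted homogeneous of degree $p$ when
$q_\gamma$ has weight $\hgt\gamma+1$. Hence the linear part of $P_\fa(f_J+q)$ is a multiple of $q_\delta$, and the
basic invariants of $\fa$ of lower degree vanish at $f_J+e_\delta$. The component of $f_J+e_\delta$ in $\fa$ is a cyclic element, which is
not nilpotent, see \cite{K1}. So the multiple is nonzero, and the first claim follows.

The function $x\mapsto\det(\ad x|_{\g_1})$ is an invariant polynomial on $\s$. It is nonzero on the Cartan
subalgebra of $\s$. The elements $f_J+q$ map onto the adjoint quotient of $\s$, see \cite{K2}. Therefore, for generic
$q$, the determinant of $\ad X$ on $\g_1$ does not vanish at $t=1$. If $\g=\sln_n$, then the determinant of
$\ad(f_J+te_\delta)$ on each $U_i$ is a nonzero multiple of $t$.
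\end{proof}

\begin{lem}\label{lem eis}
Let $X$ be good, let $k\in L(\cO)$, and let $\mathfrak q\subset\s$ be a proper parabolic subalgebra. Then
$\Ad(k)X\notin\mathfrak q(\cO)+t^2\s(\cO)$.
\end{lem}
\begin{proof}
Choose $\fa\not\subset\mathfrak q$ and a Levi subalgebra $\mathfrak m$ of $\mathfrak q\cap\fa$. If the claim fails, then
$P_\fa(X)\equiv P_\fa(Z)$ modulo $t^2$ for some $Z\in\mathfrak m(\cO)$ with $Z(0)$ nilpotent. All basic invariants of
$\mathfrak m$ have degree less than $h_\fa$, so $P_\fa|_{\mathfrak m}$ is a polynomial in them without constant and linear terms.
Each of them vanishes at $Z(0)$. Hence $P_\fa(Z)\in t^2\cO$, which contradicts (1).
\end{proof}

\section{Birkhoff standard form}\label{sec form}

\subsection{The function $b_\g(r)$}
A {\it $\g$-system} is an operator $\nabla=\vt+A(z)$, where $A$ is the germ at $\infty$ of a $\g$-valued meromorphic
function. It has {\it Poincar\'e rank at most $r$} if $A\in z^r\g(\cO)$. Two $\g$-systems are {\it equivalent} if they are related by
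\[
\nabla\mapsto g^{-1}\nabla g=\vt+\Ad(g^{-1})A+g^{-1}\vt g,
\]
where $g$ is the germ at $\infty$ of a $G$-valued meromorphic function. A {\it standard form} of $\nabla$ is an
equivalent system $\vt+B$ with $B\in\g[z]$. Its {\it degree} is $\deg B$.

For $r\in\Z_{>0}$, let $b_\g(r)\in\Z\cup\{\infty\}$ be the least $R$ such that every $\g$-system of Poincar\'e rank at most $r$
has a standard form of degree at most $R$. The function $b_\g$ is nondecreasing.

\begin{rem}\label{rem groups}
A gauge transformation with values in any connected group with Lie algebra $\g$ projects to $G$. So lower bounds for
$b_\g(r)$ apply to all such groups. Similarly, if a system with coefficients in $\sln_n$ is brought to a polynomial form by a
$\mathrm{GL}_n$-valued transformation, then the traceless part of that form is a standard form in our sense.
\end{rem}

\subsection{Arbitrary simple Lie algebras}

\begin{thm}\label{thm all}
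Let $\g$ be a simple Lie algebra, $\g\ne\sln_2,\sln_3$. Then for all sufficiently large $r$ we have
\[
b_\g(r)>\Big(1+\frac1{4h^2}\Big)r.
\]
\end{thm}
Theorem \ref{thm all} is proved in Section \ref{sec proof all}.

\begin{cor}\label{cor list}
We have $b_\g(r)\leqslant r$ for all $r\geqslant 1$ if and only if $\g=\sln_2$ or $\g=\sln_3$.
\end{cor}
\begin{proof}
By \cite{JLP} and \cite{Ba}, a system of $n\leqslant 3$ equations of Poincar\'e rank $r\geqslant1$ can be brought
to a polynomial form of degree at most $r$ by a meromorphic $\mathrm{GL}_n$-valued transformation. It remains to use
Remark \ref{rem groups} and Theorem \ref{thm all}.
\end{proof}

\begin{eg}
Let $a$ be the largest even integer not exceeding $r/8$. For both $\g=\spn_4$ and $\g=\sln_4$, the system used in the
proof of Theorem \ref{thm all} is
\[
\vt+\begin{pmatrix}
0&1&0&c\\
0&0&1+z^{r+a-1}&0\\
0&z^{r-a}&0&1\\
0&0&0&0
\end{pmatrix}.
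\]
The transformation $\mathrm{diag}(1,z^{a/2},z^{-a/2},1)$ reduces its Poincar\'e rank to $r$. If $r$ is large, then for all $c\in\C$
but one, every standard form has degree greater than $65r/64$.
\end{eg}

\subsection{Self-dual systems}

\begin{thm}\label{thm sd}
Let $\g$ be $\spn_{2n}$, $\son_{2n+1}$, or $\son_{2n}$, where $n\geqslant100$. Then for all sufficiently large $r$ we have
\[
b_\g(r)\geqslant\Big(\frac53-\frac2{\sqrt n}\Big)r.
\]
\end{thm}
Theorem \ref{thm sd} is proved in Section \ref{sec proof sd}.

\section{Admissible connections}\label{sec adm}

Fix a good element $X$. The letter $C$ stands for various positive constants which depend only on $\g$ and $X$.
We assume that $r$ is larger than such a constant.

\subsection{Definition}
Let $\eta$ belong to the coroot lattice of $\s$, and let $\chi$ be a dominant coweight of $\s$. Suppose that $S\in\s[z]$
satisfies the following conditions:
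\begin{enumerate}
\item[(A1)] $S(0)=e_J$,
\item[(A2)] for every positive root $\gamma$ of $\s$, the coefficient of $f_\gamma$ in $S$ vanishes at $z=0$ to order at
least $\pr{\gamma,\chi}$,
\item[(A3)] $\Ad(z^{-\eta})S\in z^rX+\s(\cO)$.
\end{enumerate}
For $c\in\C$, consider
\begin{equation}\label{nabla}
\nabla=\vt+S+e'+ce_\beta .
\end{equation}
We have
\[
z^{-\eta}\,\nabla z^{\eta}=D+x+ce_\beta,\qquad D\in\vt+z^rX+\s(\cO),\qquad x=\Ad(z^{-\eta})e'.
\]
A further transformation by $z^{p\check\beta}$ adds a constant to $D$, multiplies $x$ by $t^p$, and multiplies $e_\beta$ by $t^{2p}$.
Taking $p$ large, we see that {\it $\nabla$ is equivalent to a system of Poincar\'e rank at most $r$}.

The operator $D$ acts on each $U_i(K)$ through the adjoint action. The operator $(\ad X)^{-1}$ lowers $\ord_\infty$
by at most a constant $C_0$, and $\vt$ does not lower it. Expanding in a geometric series, we find that $D$ is invertible on
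$U_i(K)$ for $r>C_0$, and that for $u\in\g_1(K)$
\begin{gather}
\ord_\infty D^{-1}u\geqslant\ord_\infty u+r-C_0,\label{inv1}\\
\ord_\infty\big(D^{-1}u-t^r(\ad X)^{-1}u\big)\geqslant\ord_\infty u+2(r-C_0).\label{inv2}
\end{gather}

Set $y=-D^{-1}x\in\g_1(K)$. Then
\begin{equation}\label{split}
\exp(-y)\,(D+x+ce_\beta)\exp(y)=D+\varphi e_\beta,\qquad \varphi e_\beta=ce_\beta+\tfrac12[x,y].
\end{equation}
Since $x$ and $y$ do not depend on $c$, the coefficient of $t^0$ in $\varphi\in K$ is nonzero for all $c$ but one. For such $c$ we call
$\nabla$ {\it admissible}.

In the rest of this section $\nabla$ is admissible, and $g^{-1}\nabla g=\vt+B$ is a standard form of degree at most
$r+d$, where $d\in\Z_{\geqslant0}$.

\begin{lem}\label{lem degree}
We have $g\in G(\C[z,z^{-1}])$. For every nonzero vector $v$ in a finite-dimensional $G$-module,
\begin{equation}\label{degree}
\ord_0(g^{-1}v)+\ord_\infty(g^{-1}v)\leqslant0.
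\end{equation}
\end{lem}
\begin{proof}
Write $\nabla=\vt+A$. In any representation, $g$ solves the linear equation $\vt g=gB-Ag$ with polynomial $A$ and $B$.
Therefore $g$ continues analytically to $\C^*$. It is single-valued, because it is single-valued near $\infty$.
It is meromorphic at $0$, because the equation is Fuchsian there. The same holds for $g^{-1}$. So $g^{-1}v$ is a nonzero
Laurent polynomial, which implies \eqref{degree}.
\end{proof}

\subsection{The point $z=0$}
Let $\chi'$ be the coweight of $\g$ such that $\pr{\alpha_j,\chi'}=\pr{\alpha_j,\chi}$ for $j\in J$ and $\pr{\alpha_i,\chi'}=0$ for $i\notin J$.

\begin{prop}\label{prop zero}
There is a dominant coweight $\la$ of $\g$ with the following property. If $v$ is a vector of weight $\omega$ in a
finite-dimensional $G$-module, then
\[
\ord_0(g^{-1}v)\geqslant\min_\nu\Big(\pr{\nu,\la}+\max\big(0,\pr{\omega-\nu,\chi'}\big)\Big),
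\]
where $\nu$ runs over the weights which occur in $U(\p)v$.
\end{prop}
\begin{proof}
Write $\nabla=\vt+\sum_{j\geqslant0}A_jz^j$. By (A1), $A_0=\sum_{i\in I}e_i+ce_\beta$ is regular nilpotent.
Since $\ad A_0$ has no nonzero eigenvalues, there is a unique $u\in G(\C[[z]])$ such that $u(0)=1$ and $u^{-1}\nabla u=\vt+A_0$.
In a module $V$, the coefficients of $u=\sum u_kz^k$ satisfy
\begin{equation}\label{rec}
(k+\ad A_0)u_k=-\sum_{j\geqslant1}A_ju_{k-j}.
\end{equation}
Let $\mathcal A\subset\mathrm{End}(V)[[z]]$ be the closed unital subalgebra generated by the elements $z^kw$, where $w\in\p$
has weight $\gamma$, $k\geqslant0$, and $k+\pr{\gamma,\chi'}\geqslant0$. By (A2), all $A_jz^j$ lie in $\mathcal A$. For $k>0$, the inverse of
$k+\ad A_0$ is a polynomial in $\ad A_0$. So \eqref{rec} gives $u\in\mathcal A$, and then $u^{-1}=\sum_j(1-u)^j\in\mathcal A$.
Thus the coefficients of $u^{-1}v$ lie in $U(\p)v$, and the component of weight $\nu$ has order at least
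$\max(0,\pr{\omega-\nu,\chi'})$.

It remains to show that $u^{-1}g\in z^{-\la}G(\C[[z]])$ for a dominant $\la$. The lattice $\Ad(u^{-1}g)\,\g[[z]]$ is stable
under $\vt+\ad A_0$. On the finite-dimensional spaces $z^{-p}\g[[z]]/z^p\g[[z]]$, the semisimple and nilpotent parts of this
operator are $\vt$ and $\ad A_0$. Hence the lattice is stable under both. Therefore the point $u^{-1}g$ of the affine Grassmannian
$G(\C((z)))/G(\C[[z]])$ is fixed by the rescalings of $z$ and by $\exp A_0$. The fixed points of the rescalings form the
$G$-orbits of the points $z^{-\la}$ with $\la$ dominant, see for example \cite[Chapter 8]{PS}. Such an orbit is a flag variety, and
$z^{-\la}$ is its point fixed by the positive Borel subgroup. The regular unipotent element $\exp A_0$ fixes no other point of the orbit.
\end{proof}

\subsection{The point $z=\infty$}
By the Iwasawa decomposition of $G(K)$ and the Cartan decomposition of $L(K)$, we can write
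\begin{equation}\label{iwasawa}
g=z^\eta\exp(y)\exp(w)\exp(\psi e_\beta)\,l\,k,\qquad l=k_1t^{\kappa+\mu}.
\end{equation}
Here $w\in\g_1(K)$, $\psi\in K$, $k\in G(\cO)$, $k_1\in L(\cO)$, and the integral coweight $\kappa+\mu$ is the sum of a coweight $\kappa$
which is central in $\g_0$ and a dominant coweight $\mu$ of $\s$.

For $u\in\g(K)$, set
\[
\ord_l u=\ord_\infty\Ad(l^{-1})u .
\]
Then $\ord_l[u,u']\geqslant\ord_lu+\ord_lu'$.

\begin{prop}\label{prop infty}
We have
\begin{enumerate}
\item[(i)] $0\leqslant\pr{\alpha_j,\mu}\leqslant d+1$ for all $j\in J$,
\item[(ii)] $\ord_lw\geqslant-(h-2)d-C$,
\item[(iii)] $\pr{\beta,\kappa}\leqslant r+(h-1)d+C$.
\end{enumerate}
\end{prop}
\begin{proof}
By \eqref{split}, the first four factors in \eqref{iwasawa} transform $\nabla$ into
\[
D+Dw+\Phi,\qquad \Phi=(\varphi+\vt\psi)e_\beta+\tfrac12[Dw,w],
\]
where $Dw\in\g_1(K)$ and $\Phi\in\g_2(K)$. The factor $k$ preserves the set $\vt+z^{r+d}\g(\cO)$, and $l$ preserves the grading. Hence
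\begin{equation}\label{three}
l^{-1}Dl\in\vt+z^{r+d}\g_0(\cO),\qquad \ord_l Dw\geqslant-r-d,\qquad \ord_l\Phi\geqslant-r-d.
\end{equation}

Write $k_1^{-1}Dk_1=\vt+z^rX'$. Then $X'\equiv\Ad(k_1^{-1})X$ modulo $t^2$. By the first condition in \eqref{three}, the coefficient of
$e_\gamma$ in $X'$ has order at least $\pr{\gamma,\mu}-d$. If $\pr{\alpha_j,\mu}\geqslant d+2$, then this coefficient is divisible
by $t^2$ for all positive roots $\gamma$ of $\s$ which involve $\alpha_j$. This contradicts Lemma \ref{lem eis}, and (i) is proved.

Set $M=(d+1)(h-3)/2$. By (i) and Lemma \ref{lem weights},
\begin{equation}\label{compare}
\begin{aligned}
&\big|\ord_lu-\ord_\infty u+\pr{\alpha_i,\kappa}\big|\leqslant M &&\text{for } 0\ne u\in U_i(K),\\
&\ord_lu=\ord_\infty u-\pr{\beta,\kappa} &&\text{for } u\in\g_2(K).
\end{aligned}
\end{equation}
Let $w_i$ be the component of $w$ in $U_i(K)$. From \eqref{three}, \eqref{compare}, and \eqref{inv1} we get
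\[
\ord_\infty Dw_i\geqslant\pr{\alpha_i,\kappa}-r-d-M,\qquad
\ord_\infty w_i\geqslant\pr{\alpha_i,\kappa}-d-M-C_0 .
\]
Using \eqref{compare} again, we obtain $\ord_lw_i\geqslant-d-2M-C_0$. This is (ii).

Since $\pr{\alpha_i+\alpha_{i'},\kappa}=\pr{\beta,\kappa}$, we also obtain
\[
\ord_\infty[Dw,w]\geqslant\pr{\beta,\kappa}-r-2d-2M-C_0,\qquad
\ord_\infty\Phi\geqslant\pr{\beta,\kappa}-r-d.
\]
The coefficient of $t^0$ is zero in $\vt\psi$ and nonzero in $\varphi$. So $[Dw,w]$ and $\Phi$ cannot both have positive order.
Therefore $\pr{\beta,\kappa}\leqslant r+2d+2M+C_0$, which is (iii).
\end{proof}

\begin{cor}\label{cor bound}
If $\omega$ is a dominant weight orthogonal to all roots of $\s$, then $0\leqslant\pr{\omega,\la}\leqslant\pr{\omega,\kappa}$. In particular,
\[
0\leqslant\pr{\beta,\la}\leqslant\pr{\beta,\kappa}\leqslant r+(h-1)d+C .
\]
\end{cor}
\begin{proof}
Replacing $\omega$ by a multiple, we may assume that it is the highest weight of a $G$-module. A highest weight vector $v$ is killed by $\p$.
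Hence $\ord_0(g^{-1}v)\geqslant\pr{\omega,\la}$ by Proposition \ref{prop zero}, and $\ord_\infty(g^{-1}v)=-\pr{\omega,\kappa}$ by \eqref{iwasawa}.
Now apply \eqref{degree} and Proposition \ref{prop infty}(iii).
\end{proof}

\section{Proof of main theorems}\label{sec proof}

\subsection{Proof of Theorem \ref{thm all}}\label{sec proof all}
Let $\delta$ be the highest root of a simple ideal of $\s$. Choose a good element $X=f_J+tq$ as in Lemma \ref{lem good}, with
$q=e_\delta$ if $\g=\sln_n$. Let $a$ be the largest even integer not exceeding $r/(2h)$. Set
\[
\eta=a\crho,\qquad\chi=(r-a)\crho,\qquad
S=e_J+z^{r-a}f_J+\sum_\gamma z^{r-1+a\hgt\gamma}q_\gamma e_\gamma .
\]
Conditions (A1) and (A2) are clear, and (A3) holds since $\Ad(z^{-\eta})S=t^ae_J+z^rX$. Choose $c$ so that the connection
\eqref{nabla} is admissible.

Suppose that $\nabla$ has a standard form of degree at most $r+d$, where $d=\lfloor r/(4h^2)\rfloor$. We show that for large $r$
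the vector $v=e_\delta$ of the adjoint representation violates \eqref{degree}. Since $h\geqslant4$, we have $a\leqslant r/8$ and, by Corollary
\ref{cor bound},
\begin{equation}\label{sizes}
\pr{\beta,\la}\leqslant\pr{\beta,\kappa}\leqslant\frac{17r}{16}+C,\qquad M=\frac{(d+1)(h-3)}2\leqslant\frac r{32}+C .
\end{equation}

\medskip

{\it The order at $0$.} The weights $\nu$ in Proposition \ref{prop zero} are weights of $\p$. If $\nu$ is zero or a positive root, then
$\pr{\nu,\la}\geqslant0$. Otherwise $\nu$ is a negative root of $\s$, and
\[
\pr{\nu,\la}+\pr{\delta-\nu,\chi'}\geqslant-\pr{\beta,\la}+2(r-a)>0 .
\]
Therefore
\begin{equation}\label{zero all}
\ord_0(g^{-1}v)\geqslant0 .
\end{equation}

\medskip

{\it The factor $\exp(y)$.} We claim that
\begin{equation}\label{small}
\ord_l[y,v]\geqslant0,\qquad\ord_l[y,[y,v]]\geqslant0 .
\end{equation}
By Lemma \ref{lem weights}, $x=z^{a(h-3)/2}e'$. So $\ord_\infty x\geqslant-r/4$, and $\ord_\infty y\geqslant3r/4-C$ by \eqref{inv1}.
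By \eqref{compare} and \eqref{sizes},
\[
\ord_l[y,[y,v]]\geqslant\frac{3r}2-\frac{17r}{16}-C>0 .
\]
If $\g\ne\sln_n$, then $\pr{\alpha_i,\kappa}=\pr{\beta,\kappa}/2$ for the index $i\notin J$, and
\[
\ord_l[y,v]\geqslant\frac{3r}4-\frac{17r}{32}-\frac r{32}-C>0 .
\]

Let $\g=\sln_n$. Write $\kappa=\mathrm{diag}(\kappa_1,\kappa_0,\dots,\kappa_0,-\kappa_2)$, where $\kappa_0=(\kappa_2-\kappa_1)/(n-2)$.
Corollary \ref{cor bound}, applied to the first and last fundamental weights, gives $\kappa_1,\kappa_2\geqslant0$. Since
$\pr{\beta,\kappa}=\kappa_1+\kappa_2$ and $n\geqslant4$, we get
\[
\pr{\alpha_i,\kappa}\leqslant\tfrac32\pr{\beta,\kappa},\qquad i\notin J .
\]
Each $U_i$ is the vector representation of $\s=\sln_{n-2}$ or its dual. In such a module $e_\delta$ kills all weight vectors but the lowest one.
Hence $(\ad X)^{-1}e_i$ is a vector of the second lowest weight, and it commutes with $v$. By \eqref{inv2},
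$\ord_\infty[y,v]\geqslant7r/4-C$. Thus
\[
\ord_l[y,v]\geqslant\frac{7r}4-\frac{51r}{32}-\frac r{32}-C>0 .
\]
This proves \eqref{small} in all cases.

\medskip

{\it The order at $\infty$.} By Proposition \ref{prop infty}(i), $\ord_lv\geqslant-(d+1)\hgt\delta$. By \eqref{small}, the same bound holds for
\[
v'=\exp(-\ad y)v=v-[y,v]+\tfrac12[y,[y,v]]\in\p(K).
\]
On $\p(K)$ we have $(\ad w)^3=0$ and $\ad e_\beta=0$. Also $\Ad(z^{-\eta})v=t^{a\hgt\delta}v$. So \eqref{iwasawa} and Proposition
\ref{prop infty}(ii) give
\begin{align*}
\ord_\infty(g^{-1}v)&=a\hgt\delta+\ord_l\big(\exp(-\ad w)v'\big)\\
&\geqslant(a-d-1)\hgt\delta-2(h-2)d-C\\
&\geqslant a-(2h-3)d-C\ \geqslant\ \frac{3r}{4h^2}-C .
\end{align*}
For large $r$ this is positive. Together with \eqref{zero all}, it contradicts \eqref{degree}. Since $\nabla$ is equivalent to a system of
Poincar\'e rank at most $r$, the theorem follows. \qed

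\subsection{Proof of Theorem \ref{thm sd}}\label{sec proof sd}
We use the standard coordinates. Thus $\alpha_i=\ep_i-\ep_{i+1}$ for $i<n$, and $\alpha_n$ equals $2\ep_n$, $\ep_n$, $\ep_{n-1}+\ep_n$
for $\spn_{2n}$, $\son_{2n+1}$, $\son_{2n}$, respectively. Set $s=1$ in the symplectic case, $s=2$ in the orthogonal cases, and $m=n-s$.

Let $\fa\subset\s$ be the ideal with simple roots $\alpha_{s+1},\dots,\alpha_n$. It belongs to the same series as $\g$ and has rank $m$.
Let $\delta$ be its highest root, $\crho_\fa$ the half-sum of its positive coroots, and $W$ its vector representation.
If $s=1$, then $\beta=2\ep_1$, $\s=\fa$, and $\g_1=W$. If $s=2$, then $\beta=\ep_1+\ep_2$, $\s=\sln_2\oplus\fa$, and $\g_1=\C^2\otimes W$.

\medskip

{\it The connection.} Let $\sigma$ be the element of the Weyl group which reverses the order of $\ep_{s+1},\dots,\ep_n$. It sends the
simple roots of $\fa$ to $-\alpha_{s+1},\dots,-\alpha_{n-1}$ and $\gamma=\sigma\alpha_n$. The roots $\gamma$ and $\sigma\delta$ are positive. Set
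\[
X=\sum_{s<i<n}e_i+f_\gamma+te_{\sigma\delta}+(s-1)(f_1+te_1).
\]
This element is conjugate under $L$ to one of the form considered in Lemma \ref{lem good}, so it satisfies condition (1) in the
definition of a good element. If $s=1$, its determinant on $W$ is a nonzero multiple of $t$. If $s=2$, its eigenvalues on $\C^2$ are
$\pm t^{1/2}$, while its eigenvalues on $W$ are constant multiples of $t^{1/h_\fa}$, and $h_\fa>2$. In both cases $\ad X$ is invertible on $\g_1(K)$.
Thus $X$ is good.

Let $r$ be even, and let $H$ be the least even integer such that $H\geqslant r(n+1)/3$. Let $\tau$ be the coweight with $s$ coordinates $0$
followed by $m$ coordinates $1$. Set
\[
\eta=r\,\sigma\crho_\fa-H\tau,\qquad\chi=H\tau,\qquad S=z^r\Ad(z^\eta)X+e_n+(s-1)e_1 .
\]
Then $\eta$ lies in the coroot lattice of $\fa$, and $\chi$ is a dominant coweight of $\s$. We have $\pr{\alpha_i,\eta}=-r$ for $s<i<n$, and
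$\pr{\gamma,\eta}=r-\pr{\gamma,\chi}$. Hence
\[
S=e_J+z^{\pr{\gamma,\chi}}f_\gamma+z^{r-1+\pr{\sigma\delta,\eta}}e_{\sigma\delta}+(s-1)(z^rf_1+z^{r-1}e_1).
\]
Both $\hgt\delta$ and $\hgt\gamma$ are at least $m$, so both $\pr{\sigma\delta,\eta}$ and $\pr{\alpha_n,\eta}$ are at least $rm-2H>0$.
Conditions (A1)--(A3) follow. Choose $c$ so that the connection \eqref{nabla} is admissible.

Suppose that $\nabla$ has a standard form of degree at most $r+d$, where $0\leqslant d\leqslant2r/3$. Since $h\leqslant2n$, Corollary \ref{cor bound}
shows that for large $r$
\begin{equation}\label{4H}
0\leqslant\pr{\beta,\la}\leqslant\pr{\beta,\kappa}\leqslant\frac{(4n+1)r}3+C\leqslant4H .
\end{equation}

Let $k$ be the integer such that $2\sqrt n\leqslant k<2\sqrt n+2$ and $s+k$ is even. The $(s+k)$-th exterior power of the vector
representation of $\g$ is a $G$-module. Let $v_i$ be a nonzero vector of weight $\ep_i$ in the vector representation. Consider
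\[
v=v_1\wedge\dots\wedge v_s\wedge v_{n-k+1}\wedge\dots\wedge v_n ,
\]
and let $\omega$ be its weight. The vector $v$ lies in the subspace
\[
E=v_1\wedge\dots\wedge v_s\wedge{\textstyle\bigwedge^k}W,
\]
which is stable under $L$ and is killed by $\g_1\oplus\g_2$.

\medskip

{\it The order at $0$.} A weight of $E$ has the form $\nu=\ep_1+\dots+\ep_s+\sum_{j>s}c_j\ep_j$, where $c_j\in\{0,\pm1\}$ and at most $k$
of the $c_j$ are nonzero. With $\la_j=\pr{\ep_j,\la}$ we have
\begin{equation}\label{weights E}
\pr{\nu,\la}+\pr{\omega-\nu,\chi'}=\la_1+\dots+\la_s+kH+\sum_{j>s}c_j(\la_j-H).
\end{equation}
For $j>s$, dominance and \eqref{4H} give $\la_j\leqslant\pr{\beta,\la}/2\leqslant2H$. Moreover, $\la_j\geqslant0$ for $j<n$, and $\la_n\geqslant-\la_1$.
So $|\la_j-H|\leqslant H$ for $s<j<n$, and $|\la_n-H|\leqslant H+\la_1$. Hence \eqref{weights E} is nonnegative, and
$\ord_0(g^{-1}v)\geqslant0$ by Proposition \ref{prop zero}.

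\medskip

{\it The order at $\infty$.} Set $\varpi=\ep_{s+1}+\dots+\ep_{s+k}$ and $T=\pr{\varpi,\crho_\fa}$. Then
\[
T\geqslant k(m-k)\geqslant k(n-k-2),\qquad\pr{\omega,\eta}=rT-kH .
\]
The weight $\varpi$ is a nonnegative combination of simple roots of $\fa$. By Proposition \ref{prop infty}(i) and \eqref{4H}, every weight $\nu$ of $E$ satisfies
\[
\pr{\nu,\mu}\leqslant\pr{\varpi,\mu}\leqslant(d+1)T,\qquad\pr{\nu,\kappa}=\frac s2\pr{\beta,\kappa}\leqslant4H .
\]
The three exponentials in \eqref{iwasawa} act trivially on $E$. Therefore
\[
\ord_\infty(g^{-1}v)=\pr{\omega,\eta}+\ord_\infty(l^{-1}v)\geqslant(r-d-1)T-(k+4)H .
\]

\medskip

By \eqref{degree}, the last expression is not positive. Hence
\[
r-d-1\leqslant\frac{(k+4)H}{k(n-k-2)}\leqslant\Big(1+\frac4k\Big)\frac{n+1}{n-k-2}\cdot\frac r3+C .
\]
For $n\geqslant100$ we have $k+3\leqslant2.5\sqrt n$ and $n-k-2\geqslant0.76\,n$. So
\[
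\Big(1+\frac4k\Big)\frac{n+1}{n-k-2}\leqslant\Big(1+\frac2{\sqrt n}\Big)\Big(1+\frac{3.3}{\sqrt n}\Big)\leqslant1+\frac{5.97}{\sqrt n},
\]
and $d\geqslant(2/3-1.99/\sqrt n)\,r-C$. This inequality also holds if $d>2r/3$. We conclude that
\[
b_\g(r)\geqslant\Big(\frac53-\frac{1.99}{\sqrt n}\Big)r-C
\]
for all large even $r$. Since $b_\g$ is nondecreasing, the theorem follows. \qed

\begin{thebibliography}{JLP}

\bibitem[Ba]{Ba} W. Balser, {\it Meromorphic transformation to Birkhoff standard form in dimension three},
J. Fac. Sci. Univ. Tokyo Sect. IA Math. {\bf 36} (1989), 233--246.

\bibitem[BB]{BB} W. Balser, A. A. Bolibruch, {\it Transformation of reducible equations to Birkhoff standard form},
Ulmer Seminare \"uber Funktionalanalysis und Differentialgleichungen, 1997.

\bibitem[Bi]{Bi} G. D. Birkhoff, {\it Equivalent singular points of ordinary linear differential equations},
Math. Ann. {\bf 74} (1913), 134--139.

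\bibitem[Bo1]{Bo1} A. A. Bolibruch, {\it The Riemann--Hilbert problem}, Russian Math. Surveys {\bf 45} (1990), no. 2, 1--58.

\bibitem[Bo2]{Bo2} A. A. Bolibruch, {\it On analytic transformation to Birkhoff standard form},
Trudy Mat. Inst. Steklov. {\bf 203} (1994).

\bibitem[Bo3]{Bo3} A. A. Bolibruch, {\it Meromorphic transformation to the Birkhoff standard form in small dimensions},
Proc. Steklov Inst. Math. {\bf 225} (1999).

\bibitem[DS]{DS} V. Drinfeld, V. Sokolov, {\it Lie algebras and equations of Korteweg--de Vries type},
J. Soviet Math. {\bf 30} (1985), 1975--2036.

\bibitem[FG]{FG} E. Frenkel, B. Gross, {\it A rigid irregular connection on the projective line},
Ann. of Math. (2) {\bf 170} (2009), 1469--1512.

\bibitem[Ga]{Ga} F. R. Gantmacher, {\it The theory of matrices}, Vol. 2, Chelsea, New York, 1959.

\bibitem[JLP]{JLP} W. Jurkat, D. Lutz, A. Peyerimhoff, {\it Birkhoff invariants and effective calculations for meromorphic
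linear differential equations}, I, J. Math. Anal. Appl. {\bf 53} (1976), 438--470; II, Houston J. Math. {\bf 2} (1976), 207--238.

\bibitem[K1]{K1} B. Kostant, {\it The principal three-dimensional subgroup and the Betti numbers of a complex simple Lie group},
Amer. J. Math. {\bf 81} (1959), 973--1032.

\bibitem[K2]{K2} B. Kostant, {\it Lie group representations on polynomial rings}, Amer. J. Math. {\bf 85} (1963), 327--404.

\bibitem[L]{L} A. H. M. Levelt, {\it Hypergeometric functions}, Indag. Math. {\bf 23} (1961), 361--403.

\bibitem[Ma]{Ma} P. Masani, {\it On a result of G. D. Birkhoff on linear differential systems},
Proc. Amer. Math. Soc. {\bf 10} (1959), 696--698.

\bibitem[PS]{PS} A. Pressley, G. Segal, {\it Loop groups}, Oxford University Press, 1986.

\bibitem[T]{T} H. L. Turrittin, {\it Reduction of ordinary differential equations to the Birkhoff canonical form},
Trans. Amer. Math. Soc. {\bf 107} (1963), 485--507.

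\end{thebibliography}

\end{document}
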